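\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PMod}{\operatorname{PMod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{corintro}[thm]{Corollary}
\newtheorem{propos}{Proposition}[section]
\newtheorem{lem}[propos]{Lemma}
\newtheorem{fact}[propos]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[propos]{Definition}
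\newtheorem{problem}[propos]{Problem}
\numberwithin{equation}{section}

\title{Finite presentability of the Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Torelli group $\I_g$ of a closed surface is finitely presented for every $g\ge3$. For $g=3$ this strengthens Gaifullin's theorem that $H_2(\I_3;\Z)$ is finitely generated, and it is optimal, since $\I_3$ is not of type~$F_3$. We also prove that $\I_g$ is of type~$F_{g-2}$. The main step is to show that the images of a relation of~$\I_g$ under all powers of a Dehn twist follow from finitely many relations. We pass from one Dehn twist to the whole mapping class group by means of the bounded generation of $\Sp_{2g}(\Z)$ and the centrality of symplectic~$K_2$. Genus three requires, in addition, Morse theory on two complexes of cycles.
\end{abstract}

\maketitle

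\section{Introduction}

\subsection{Main result}
Denote by $\Mod(\Sigma_g)$ the mapping class group of a closed oriented surface of genus~$g$, and put $H=H_1(\Sigma_g;\Z)$. The \textit{Torelli group} is defined by the exact sequence
\begin{equation}\label{eq_I}
1\longrightarrow\I_g\longrightarrow\Mod(\Sigma_g)\longrightarrow\Sp(H)\longrightarrow1,
\end{equation}
where $\Sp(H)\cong\Sp_{2g}(\Z)$. The group $\I_2$ is free of infinite rank (Mess~\cite{Mes92}), whereas $\I_g$ is finitely generated for $g\ge3$ (Johnson~\cite{Joh83}). The question whether the latter groups are finitely presented goes back to Birman \cite[Appendix, Problem~29]{Bir74}; see also \cite[Problem~2.9]{Kir97}. To our knowledge it has not been settled for any $g\ge3$.

Recent progress concerns the homological consequences of a positive answer. Kassabov and Putman~\cite{KaPu20} showed that $H_2(\I_g;\Z)$ is a finitely generated $\Sp(H)$-module. Minahan and Putman~\cite{MiPu25} showed that $\dim H_2(\I_g;\mathbb Q)<\infty$ for $g\ge5$. Gaifullin then proved that the abelian group $H_k(\I_g;\Z)$ is finitely generated for $k\le g-2$ \cite{Gai26a}, and also for $(g,k)=(3,2)$ \cite{Gai26b}. We answer the original question.

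\begin{thm}\label{thm_main}
The group $\I_g$ is finitely presented for every $g\ge3$.
\end{thm}

The case $g=3$ implies the main theorem of~\cite{Gai26b}, which we do not use. It also determines the finiteness properties of~$\I_3$ completely. Indeed, $H_3(\I_3;\Z)$ is not finitely generated (Johnson--Millson, see~\cite{Mes92}), so $\I_3$ is not of type~$F_3$. Here \textit{type}~$F_n$ means having a classifying space with finite $n$-skeleton. The finite generation theorem of~\cite{Gai26a} can be strengthened in the same way.

\begin{thm}\label{thm_Fn}
The group $\I_g$ is of type $F_{g-2}$ for every $g\ge3$.
\end{thm}

\begin{corintro}
Theorems~\ref{thm_main} and~\ref{thm_Fn} also hold for the Torelli group of a surface with one puncture or one boundary component.
\end{corintro}

\begin{proof}
These groups are extensions of $\I_g$ by the fundamental groups of $\Sigma_g$ and of its unit tangent bundle, which are closed aspherical manifolds.
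\end{proof}

\subsection{Tame subgroups}\label{subsection_tame}
For $x\in H$, let $t_x(v)=v+(v\cdot x)x$ be the symplectic transvection. Gaifullin's strategy in \cite{Gai26a,Gai26b} is to control the action of one transvection on homology and then to apply bounded generation of $\Sp_{2g}(\Z)$. We follow this strategy with relations in place of homology classes. The new difficulty is that $\Sp_{2g}(\Z)$ does not act on relations: automorphisms have to be lifted to a free group, and the lifts do not compose correctly.

Consider an exact sequence
\begin{equation}\label{eq_NGQ}
1\longrightarrow N\longrightarrow G\longrightarrow Q\longrightarrow1,\qquad N=F/R,
\end{equation}
where $F$ is a free group of finite rank. A subset of~$R$ is \textit{bounded} if it lies in the normal closure of a finite subset of~$R$. Thus $N$ is finitely presented if and only if $R$ is bounded.

A \textit{lift} of $q\in Q$ is an endomorphism of~$F$ that induces on~$N$ the conjugation by a preimage of~$q$ in~$G$. A family of lifts $(\varphi_i)_{i\in I}$ is \textit{admissible} if the set $\{\varphi_i(w)\mid i\in I\}$ is bounded for each $w\in R$. For a normal subgroup $A\le R$ of~$F$, we write $\varphi\equiv_A\psi$ if the homomorphisms $F\to F/A$ given by $\varphi$ and~$\psi$ differ by an inner automorphism of~$F/A$. Two families of lifts of the same elements $q_i$ are \textit{equivalent}, written $(\varphi_i)\sim(\psi_i)$, if there is one bounded~$A$ such that $\varphi_i\equiv_A\psi_i$ for all~$i$.

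\begin{defin}\label{defin_tame}
A finitely generated subgroup $P\le Q$ is \textit{tame} if there is an admissible family $(\varphi_p)_{p\in P}$, where $\varphi_p$ is a lift of~$p$, such that
$(\varphi_{ps})_{p\in P}\sim(\varphi_p\varphi_s)_{p\in P}$ for each fixed $s\in P$.
\end{defin}

Theorem~\ref{thm_main} is a consequence of the next two results.

\begin{thm}\label{thm_crit}
Suppose that in~\eqref{eq_NGQ} the group $G$ is finitely presented and $Q=\Sp_{2g}(\Z)$ with $g\ge3$. If $\langle t_x\rangle$ is tame for some primitive~$x$, then $N$ is finitely presented.
\end{thm}

\begin{thm}\label{thm_tame}
If $g\ge3$ and $x\in H$ is primitive, then $\langle t_x\rangle$ is tame with respect to~\eqref{eq_I}.
\end{thm}

\subsection{Genus three}
For $g\ge4$, we derive Theorem~\ref{thm_tame} from the simple connectivity of the complex of homologous curves. For $g=3$ this complex is a graph, and we need a substitute.

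Recall the complex of cycles $\CB(x)$ of Bestvina, Bux, and Margalit~\cite{BBM10}. Its points are the formal sums $z=\sum n_i\gamma_i$ with real $n_i>0$, where the $\gamma_i$ are disjoint pairwise non-isotopic oriented curves, $\sum n_i[\gamma_i]=x$, and no nonempty subset of the classes $[\gamma_i]$ sums to zero. The cycles with a given support form an open cell, whose closure is a convex polytope. The complex $\CB(x)$ is contractible and has dimension $2g-3$. The \textit{rank} of a cell is the rank of the subgroup of~$H$ spanned by the curves in its support.

\begin{thm}\label{thm_rank2}
For $g=3$, the subcomplex $\CB'\subseteq\CB(x)$ formed by the cells of rank at most~$2$ is simply connected.
\end{thm}

\begin{thm}\label{thm_stab}
Let $\alpha$ be a non-separating curve on~$\Sigma_3$, and let $(\I_3)_\alpha\to\I_2$ be the homomorphism obtained by cutting along~$\alpha$ and gluing in two discs.

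\textnormal{(1)} The kernel of this homomorphism is finitely generated.

\textnormal{(2)} The inclusion into $(\I_3)_\alpha$ of any finitely generated subgroup factors through a finitely presented group.
\end{thm}

\subsection{Notation and conventions}
Curves are simple, closed, and taken up to isotopy. The Dehn twist $T_\gamma$ acts on~$H$ by~$t_{[\gamma]}$. We write $\ncl{W}$ for the normal closure of~$W$, and $\Gamma_\sigma$ for the pointwise stabilizer of a cell~$\sigma$ in a group~$\Gamma$. Simply connected spaces are connected. See~\cite{FaMa12} for standard facts on mapping class groups.

We call the two sides of an oriented curve \textit{lower} and \textit{upper}, in such a way that a subsurface~$Y$ lies on the lower side of its oriented boundary~$\partial Y$. Let $S$ be a component of a surface cut along oriented curves. A boundary circle of~$S$ is a \textit{top} if $S$ lies on its lower side, and a \textit{bottom} otherwise. When discussing curves on~$S$, we treat its boundary circles as punctures.

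\subsection{Outline of the paper}
In Part~1 (Sections \ref{section_tame}--\ref{section_main}) we prove Theorem~\ref{thm_crit} and derive Theorems \ref{thm_tame} and~\ref{thm_main} from Theorems \ref{thm_rank2} and~\ref{thm_stab}. For $g\ge4$ this part gives the whole proof. In Part~2 (Sections \ref{section_links}--\ref{section_end}) we prove Theorems \ref{thm_rank2} and~\ref{thm_stab}, independently of Part~1. Part~3 (Section~\ref{section_Fn}) contains the proof of Theorem~\ref{thm_Fn}.

\subsection{Some open questions}
The group $H_{2g-3}(\I_g;\Z)$ is not finitely generated~\cite{Gai24}. Hence, for $g\ge3$, the largest $n$ such that $\I_g$ is of type~$F_n$ lies between $\max(2,g-2)$ and $2g-4$. Our results determine it only for $g=3$.

\begin{problem}
(1) Is $\I_g$ of type $F_{2g-4}$ for $g\ge4$?

(2) Find an explicit finite presentation of~$\I_g$. Our proof does not supply one.
\end{problem}

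\part{Derivation of Theorem~\ref{thm_main} from Theorems~\ref{thm_rank2} and~\ref{thm_stab}}

\section{Properties of tame subgroups}\label{section_tame}

Lifts have the following three properties, in which $W$ is any subset of~$R$.
\begin{itemize}
\item[(P1)] The composite of lifts of $q$ and~$q'$ is a lift of~$qq'$. A lift $\varphi$ maps $R$ to~$R$, and $\varphi(\ncl{W})\subseteq\ncl{\varphi(W)}$.
\item[(P2)] The relation $\equiv_A$ is an equivalence relation. If $\varphi\equiv_A\psi$, then $\varphi(W)\subseteq\ncl{A\cup\psi(W)}$, and for any lift~$\theta$ we have $\varphi\theta\equiv_A\psi\theta$ and $\theta\varphi\equiv_{\ncl{\theta(A)}}\theta\psi$.
\item[(P3)] Any two lifts of the same element satisfy $\varphi\equiv_A\psi$ for some bounded~$A$.
\end{itemize}
The first two are immediate, and the third holds because $F$ has a finite basis. It is essential that composing with $\theta$ on the right in~(P2) does not enlarge~$A$.

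By (P1), the images of a bounded set under all members of an admissible family form a bounded set. So, by~(P2), the equivalence classes of admissible families indexed by~$I$ form a monoid $\CO(I)$ under termwise composition. Reindexing along any map $I'\to I$ preserves admissibility and equivalence. By~(P3), constant families define a homomorphism $Q\to\CO(I)$, $q\mapsto[q]$. In particular, the elements~$s$ that satisfy the condition of Definition~\ref{defin_tame} form a subgroup, so it suffices to check that condition on generators.

\begin{lem}\label{lem_unique}
Let $P\le Q$ be finitely generated, and let $(\alpha_{j,p})$ and $(\beta_{j,p})$ be admissible families indexed by $J\times P$. Suppose that $(\alpha_{j,1})\sim(\beta_{j,1})$ and that, for each $s\in P$,
$$
(\alpha_{j,ps})\sim(\alpha_{j,p})[s],\qquad(\beta_{j,ps})\sim(\beta_{j,p})[s].
$$
Then $(\alpha_{j,p})\sim(\beta_{j,p})$.
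\end{lem}

\begin{proof}
Fix lifts $\theta_s$ of the elements~$s$ of a finite symmetric generating set of~$P$. Choose one bounded~$A$ that realizes the first equivalence and the displayed equivalences for these~$s$. If $\alpha_{j,p}\equiv_A\beta_{j,p}$, then
$\alpha_{j,ps}\equiv_A\alpha_{j,p}\theta_s\equiv_A\beta_{j,p}\theta_s\equiv_A\beta_{j,ps}$.
The lemma follows by induction on the word length of~$p$.
\end{proof}

\begin{propos}\label{propos_tame}
\textnormal{(1)} If $P$ is tame, then $(p_i)\mapsto(\varphi_{p_i})$ defines a homomorphism $\rho_P\colon P^I\to\CO(I)$ that is independent of the family in Definition~\ref{defin_tame}. Every finitely generated subgroup $P'\le P$ is tame, and $\rho_{P'}$ is the restriction of~$\rho_P$.

\textnormal{(2)} If $P$ is tame and $q\in Q$, then $qPq^{-1}$ is tame, and $\rho_{qPq^{-1}}(qpq^{-1})=[q]\rho_P(p)[q]^{-1}$ for all $p\in P^I$.

\textnormal{(3)} If $P=P_1\ltimes P_2\le Q$ and both $P_1$ and~$P_2$ are tame, then $P$ is tame.
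\end{propos}

\begin{proof}
Independence of the family is Lemma~\ref{lem_unique} with $J$ a point. Multiplicativity is the same lemma with $J=P$, $\alpha_{j,p}=\varphi_{jp}$, and $\beta_{j,p}=\varphi_j\varphi_p$. For $P'$ we restrict the family, and in~(2) we compose it with fixed lifts of $q$ and~$q^{-1}$.

In (3), assign to $p_1p_2$ the lift $\varphi_{p_1}\varphi_{p_2}$. The required equivalence is clear for $s\in P_2$. For $s\in P_1$, assertion~(2) gives
$(\varphi_{p_1}\varphi_{p_2}\varphi_s)\sim(\varphi_{p_1}\varphi_s\varphi_{s^{-1}p_2s})\sim(\varphi_{p_1s}\varphi_{s^{-1}p_2s})$.
\end{proof}

\section{Proof of Theorem~\ref{thm_crit}}\label{section_crit}

For a commutative ring~$K$, let $e_\alpha(a)\in\Sp_{2g}(K)$ be the root elements, where $\alpha$ is a root of type~$C_g$ and $a\in K$. The \textit{Steinberg group} $\St(K)$ has generators $x_\alpha(a)$. Its defining relations are $x_\alpha(a)x_\alpha(b)=x_\alpha(a+b)$ and the Chevalley commutator formulas for $[x_\alpha(a),x_\beta(b)]$ with $\beta\ne\pm\alpha$.

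\begin{fact}[Tavgen~\cite{Tav91}]\label{fact_Tavgen}
For $g\ge2$, there are roots $\alpha_1,\ldots,\alpha_m$ such that $\Sp_{2g}(\Z)=e_{\alpha_1}(\Z)\cdots e_{\alpha_m}(\Z)$.
\end{fact}

\begin{fact}[Lavrenov, Voronetsky; see the main theorem of~\cite{LSV}]\label{fact_K2}
For $g\ge3$ and any commutative ring~$K$, the kernel of $\St(K)\to\Sp_{2g}(K)$ is central.
\end{fact}

Throughout this section we assume the hypotheses of Theorem~\ref{thm_crit}.

\begin{propos}\label{propos_psi}
There is an admissible family $(\psi_{p,q})$ indexed by $Q\times Q$ such that $\psi_{p,q}$ is a lift of $q^{-1}pq$ and $(\psi_{p,q})[s]\sim[s](\psi_{p,qs})$ for each $s\in Q$.
\end{propos}

\begin{proof}
We use Proposition~\ref{propos_tame}. All transvections $t_y$ with $y$ primitive are conjugate, so the long root subgroups are tame. A short root subgroup is generated by $t_{a+b}t_a^{-1}t_b^{-1}$, where $a,b$ are distinct symplectic basis vectors with $a\cdot b=0$. It lies in $\langle t_a\rangle\times\langle t_b\rangle\times\langle t_{a+b}\rangle$, so it is tame as well. The group~$U$ generated by the root subgroups of any system of positive roots is an iterated semidirect product of these subgroups. Hence $U$ is tame.

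Put $I=Q\times Q$ and $K=\Z^I$, so that $\Sp_{2g}(K)=Q^I$. Send $x_\alpha(a)$ to $\rho_{e_\alpha(\Z)}(e_\alpha(a))\in\CO(I)$. The roots that occur in any one defining relation of $\St(K)$ lie in a common positive system. The relation holds in the corresponding group~$U^I$, and $\rho_U$ is a homomorphism. We therefore obtain a homomorphism $\rho\colon\St(K)\to\CO(I)$.

By Fact~\ref{fact_Tavgen}, there are functions $a_i\colon Q\to\Z$ with $q=\prod_ie_{\alpha_i}(a_i(q))$. For a function $r\colon I\to Q$, put $\xi_r=\prod_ix_{\alpha_i}(a_i\circ r)\in\St(K)$. Regard $p$, $q$, $qs$, and~$s$ as functions of $(p,q)\in I$, and let $(\psi_{p,q})$ represent $\rho(\xi_q^{-1}\xi_p\xi_q)$. The homomorphism $\rho$ commutes with reindexing, so $(\psi_{p,qs})$ represents $\rho(\xi_{qs}^{-1}\xi_p\xi_{qs})$. By Fact~\ref{fact_K2}, $\xi_{qs}$ and $\xi_q\xi_s$ differ by a central element. Thus
$$
\xi_{qs}^{-1}\xi_p\xi_{qs}=\xi_s^{-1}\bigl(\xi_q^{-1}\xi_p\xi_q\bigr)\xi_s.
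$$
It remains to note that $\rho(\xi_s)=[s]$.
\end{proof}

Fix a finite symmetric generating set $S$ of~$G$ that contains a generating set of~$N$. For $s\in S$, choose an endomorphism $\theta_s$ of~$F$ that induces the conjugation by~$s$ on~$N$. For a word $u=s_1\cdots s_k$, put $\theta_u=\theta_{s_1}\cdots\theta_{s_k}$, and let $\bar u$ be the image of~$u$ in~$Q$. For $W\subseteq R$, put $\overline W=\ncl{\bigcup_u\theta_u(W)}$. The next lemma is essentially known; compare~\cite{KaPu20}.

\begin{lem}\label{lem_L}
We have $R=\overline W$ for some finite set $W\subseteq R$.
\end{lem}

\begin{proof}
Present $G$ as a monoid on~$S$ by finitely many relations $u=1$. Let $W$ consist of the elements $\theta_u(a)a^{-1}$ for these~$u$ and for $a$ in a basis of~$F$. Then the maps $\theta_s$ define an action of $G$ on~$F/\overline W$. Since $N$ is finitely generated, $G$ is finitely presented, and $Q$ is of type~$F_3$ \cite{BoSe73}, the 1-2-3 theorem of~\cite{BBMS00} says that $G\times_QG\cong N\rtimes G$ is finitely presented. Hence the kernel $R/\overline W$ of $(F/\overline W)\rtimes G\to N\rtimes G$ is normally generated by finitely many elements. Add representatives of them to~$W$.
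\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_crit}]
Take $W$ from Lemma~\ref{lem_L}, and let $R_r$ be the normal closure of the sets $\theta_u(W)$ for all words~$u$ of length at most~$r$. Then $R_r$ is bounded, every bounded set lies in some~$R_r$, and $R_{r+1}=\ncl{R_0\cup\bigcup_s\theta_s(R_r)}$.

By Proposition~\ref{propos_psi}, there is a number $c$ such that
$$
\psi_{p,q}(R_0)\subseteq R_c,\qquad\psi_{p,q}\theta_s\equiv_{R_c}\theta_s\psi_{p,q\bar s}
$$
for all $p,q\in Q$ and $s\in S$. Induction on~$r$ gives
\begin{equation}\label{eq_additive}
\psi_{p,q}(R_r)\subseteq R_{r+c}\qquad\text{for all }p,q,r.
\end{equation}
Indeed, by (P2), $\psi_{p,q}\theta_s(R_r)\subseteq\ncl{R_c\cup\theta_s(R_{r+c})}\subseteq R_{r+c+1}$.

There are only finitely many words $u$ of length $c+1$. By~(P3), there is an~$r$ such that $\theta_u\equiv_{R_r}\psi_{\bar u,1}$ for all of them. Then $\theta_u(R_r)\subseteq R_{r+c}$ by (P2) and~\eqref{eq_additive}, and so $R_{r+c+1}=R_{r+c}$. Thus $R_{r+c}$ is invariant under every~$\theta_s$. Therefore $R=R_{r+c}$ is bounded.
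\end{proof}

\section{An extension that detects tameness}\label{section_split}

Let $t\in Q$ have infinite order, let $\Gamma\le G$ be the preimage of~$\langle t\rangle$, and fix $T\in\Gamma$ over~$t$. We say that the preimages of~$t$ have \textit{degree one}. For a group~$L$, form the semidirect product $L^\Z\rtimes\langle\omega\rangle$, where $\omega$ has infinite order and $(\omega x\omega^{-1})_k=x_{k+1}$. Embed $\Gamma$ in $N^\Z\rtimes\langle\omega\rangle$ by $T\mapsto\omega$ and $n\mapsto(T^knT^{-k})_k$. Let $E$ be the preimage of~$\Gamma$ in the direct limit of the groups $(F/A)^\Z\rtimes\langle\omega\rangle$ over all bounded normal subgroups~$A$. We obtain an extension
$$
1\longrightarrow\CV\longrightarrow E\longrightarrow\Gamma\longrightarrow1,\qquad\CV=\varinjlim_A\,(R/A)^\Z.
$$
A \textit{splitting} of a subgroup $\Delta\le\Gamma$ is a homomorphic section $\Delta\to E$. A \textit{class} of splittings is an orbit under conjugation by~$\CV$.

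\begin{lem}\label{lem_Lang}
Any two preimages in $E$ of an element of degree one are conjugate by a unique element of~$\CV$.
\end{lem}

\begin{proof}
Write the preimages as $y\omega$ and $y'\omega$. The equation for the conjugating element~$v$ is $v_ky_kv_{k+1}^{-1}=y'_k$. It can be solved recursively in both directions, starting from $v_0=1$. If $v\in\CV$ commutes with~$y\omega$, then all $v_k$ are conjugate to~$v_0$ in one group~$F/A$. Adding a representative of $v_0$ to~$A$ kills all of them, so $v=1$.
\end{proof}

\begin{lem}\label{lem_split_tame}
If\/ $\Gamma$ has a splitting, then $\langle t\rangle$ is tame.
\end{lem}

\begin{proof}
By Lemma~\ref{lem_Lang}, there is a splitting $s$ with $s(T)=\omega$. Lift the composite $F\to N\to E$ to a homomorphism $(\varphi_k)\colon F\to F^\Z$. Then $\varphi_k$ is a lift of~$t^k$. For $w\in R$, the sequence $(\varphi_k(w))$ is trivial in~$E$, which means that it is bounded. Let $\theta$ be an endomorphism of~$F$ that induces the conjugation by~$T$. Applying the identity $s(TnT^{-1})=\omega s(n)\omega^{-1}$ to the finitely many generators of~$N$, we obtain $(\varphi_k\theta)\sim(\varphi_{k+1})$.
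\end{proof}

\begin{lem}\label{lem_local}
Let $\Delta\le\Gamma$ contain an element $z$ of degree one.

\textnormal{(1)} If $z$ is central in~$\Delta$, then each preimage of~$z$ is the value at~$z$ of a unique splitting of~$\Delta$. In particular, $\Delta$ has exactly one class of splittings.

\textnormal{(2)} Suppose that $\Delta\cap N$ is a directed union of finitely generated subgroups~$L$ normalized by~$z$, and that each inclusion $L\to N$ factors through a finitely presented group. Then $\Delta$ has a splitting.
\end{lem}

\begin{proof}
Fix a preimage $\tilde z=y\omega$ of~$z$. By Lemma~\ref{lem_Lang}, an element that commutes with~$z$ has a unique preimage that commutes with~$\tilde z$. This proves~(1).

For (2), it suffices to show that each group $L\rtimes\langle z\rangle$ has exactly one splitting with $s(z)=\tilde z$, since these splittings are then compatible. The inclusion of~$L$ lifts to a homomorphism $j\colon L\to F/A$ for some bounded~$A$. Choose preimages $c_k\in F/A$ of the elements $T^kz^{-k}\in N$. Then
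$$
s(l)=\bigl(c_k\,j(z^klz^{-k})\,c_k^{-1}\bigr)_k,\qquad s(z)=\bigl(c_kc_{k+1}^{-1}\bigr)_k\,\omega
$$
is a splitting. After a conjugation we have $s(z)=\tilde z$.

For uniqueness, let $l_1,\ldots,l_m$ generate~$L$, and write $z^{\pm1}l_iz^{\mp1}$ as words in these generators. Let $s$ and~$s'$ be splittings that take $z$ to~$\tilde z$. Their images of these $2m$ relations hold in one group $(F/A)^\Z\rtimes\langle\omega\rangle$. The relations express the entries of $s(l_i)$ with indices $k\pm1$ through~$y$ and the entries of $s(l_1),\ldots,s(l_m)$ with index~$k$, and likewise for~$s'$. Enlarge $A$ so that the entries of $s(l_i)$ and $s'(l_i)$ with index~$0$ agree. Then all entries agree, so $s=s'$.
\end{proof}

\begin{propos}\label{propos_glue}
Let $\Gamma$ act on a simply connected polyhedral complex~$X$. Suppose that
\begin{enumerate}
\item for each cell~$\sigma$, the group $\Gamma_\sigma$ contains an element of degree one;
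\item for each vertex~$v$, the group $\Gamma_v$ has exactly one class of splittings;
\item for each edge~$e$, the classes at its two ends restrict to the same class on~$\Gamma_e$.
\end{enumerate}
Then $\langle t\rangle$ is tame.
\end{propos}

\begin{proof}
Let $Z_\sigma$ be the class of splittings of $\Gamma_\sigma$ obtained by restriction from a vertex of~$\sigma$. By~(3), it does not depend on the vertex. By (1) and Lemma~\ref{lem_Lang}, $\CV$ acts freely and transitively on~$Z_\sigma$. Hence the restriction maps $Z_\tau\to Z_\sigma$, for $\tau\subseteq\sigma$, are bijections, and the sets $Z_\sigma$ form a local system on~$X$. Since $X$ is simply connected, $\CV$ acts freely and transitively on the set of its global sections. This action extends to~$E$: an element $\tilde g$ over $g\in\Gamma$ takes $s\in Z_\sigma$ to the splitting $h\mapsto\tilde g\,s(g^{-1}hg)\,\tilde g^{-1}$, which lies in $Z_{g\sigma}$ by~(2). The stabilizer in~$E$ of a global section maps isomorphically onto~$\Gamma$. Now apply Lemma~\ref{lem_split_tame}.
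\end{proof}

\section{Proofs of Theorems~\ref{thm_tame} and~\ref{thm_main}}\label{section_main}

Let $\Gamma\le\Mod(\Sigma_g)$ be the preimage of $\langle t_x\rangle$. The \textit{complex of homologous curves}~$\CC_x$ is the full subcomplex of the curve complex spanned by the curves in the primitive class~$x$.

\begin{fact}\label{fact_Cx}
For $g\ge3$, the complex $\CC_x$ is $(g-3)$-connected.
\end{fact}

The homological version of this statement is due to Minahan~\cite{Min23}. The version above is Gaifullin's \cite[Theorem~1.1]{Gai26c}, whose proof also corrects mistakes in the early versions of~\cite{Min23}. Simple connectivity for $g\ge4$, which is all we need in this section, was proved independently by Putman~\cite{Put26}.

\begin{proof}[Proof of Theorem~\ref{thm_tame} for $g\ge4$]
If $\gamma$ is a vertex of a simplex $\sigma$ of~$\CC_x$, then $T_\gamma$ is a central element of degree one in~$\Gamma_\sigma$. By Lemma~\ref{lem_local}(1), Proposition~\ref{propos_glue} applies to $X=\CC_x$.
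\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_tame} for $g=3$]
We apply Proposition~\ref{propos_glue} to the complex $\CB'$ from Theorem~\ref{thm_rank2}. The curves in the support of a vertex have distinct homology classes, which are fixed by~$t_x$. Hence $\Gamma_\sigma$ fixes every curve in the support of a cell~$\sigma$. We will use the identity
\begin{equation}\label{eq_tx}
t_{n_1a_1+n_2a_2}=t_{a_1+a_2}^{\,n_1n_2}\,t_{a_1}^{\,n_1(n_1-n_2)}\,t_{a_2}^{\,n_2(n_2-n_1)},\qquad a_1\cdot a_2=0.
\end{equation}

\textsl{Step 1: cells.} If $\sigma$ has rank~$1$, then the twist about a curve in its support has degree one. If $\sigma$ has rank~$2$, choose curves $\alpha_1,\alpha_2$ in its support with independent classes $a_1,a_2$. Then $x\in\Z a_1+\Z a_2$. Every other curve in the support separates the four-holed torus $\Sigma_3\setminus(\alpha_1\cup\alpha_2)$, so its class is $\pm a_1$, $\pm a_2$, or $\pm a_1\pm a_2$. If a class of the last kind occurs, then by~\eqref{eq_tx} a multitwist about the support has degree one. In these cases $\Gamma_\sigma$ has a central element of degree one, and hence exactly one class of splittings.

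A multicurve on $\Sigma_3$ contains at most one bounding pair. So the remaining cells are the vertices with support $\alpha_1\cup\alpha_2$ and the \textit{special edges}, which have support $\alpha_1\cup\alpha_1'\cup\alpha_2$ with $\{\alpha_1,\alpha_1'\}$ a bounding pair. Each such support is disjoint from a curve of class $a_1+a_2$, so~\eqref{eq_tx} gives condition~(1). It remains to check (2) for these vertices and (3) for special edges.

\smallskip
\textsl{Step 2: uniqueness.} Let $v=n_1\alpha_1+n_2\alpha_2$. Consider the curves~$c$ on the four-holed torus $\Sigma_3\setminus(\alpha_1\cup\alpha_2)$ that bound a pair of pants with both tops or with both bottoms. Join two of them by an edge if they are disjoint. This graph is connected by Proposition~\ref{propos_torus} below. The elements
$$
z_c=T_c^{\,n_1n_2}\,T_{\alpha_1}^{\,n_1(n_1-n_2)}\,T_{\alpha_2}^{\,n_2(n_2-n_1)}\in\Gamma_v
$$
have degree one, and they commute for adjacent curves.

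Let $s,s'$ be splittings of~$\Gamma_v$. After a conjugation they agree on one~$z_c$. By Lemma~\ref{lem_local}(1) and connectivity, they then agree on every~$z_c$. For $g\in\Gamma_v$ we have $gz_cg^{-1}=z_{g(c)}$, so the element $s(g)^{-1}s'(g)\in\CV$ commutes with $s(z_c)$. It is trivial by Lemma~\ref{lem_Lang}. Thus $\Gamma_v$ has at most one class of splittings.

\smallskip
\textsl{Step 3: existence and special edges.} Cut along $\alpha_2$ and glue in two discs to obtain~$\Sigma_2$. Let $\bar\alpha$ be the image of~$\alpha_1$. Let $\Delta\le\Gamma$ consist of the elements that fix~$\alpha_2$ and whose images in $\Mod(\Sigma_2)$ fix~$\bar\alpha$. The group $\Delta\cap\I_3$ is the directed union of the preimages in $(\I_3)_{\alpha_2}$ of the finitely generated subgroups of~$(\I_2)_{\bar\alpha}$. These preimages are normalized by~$z_c$, because $z_c$ maps to a power of~$T_{\bar\alpha}$. By Theorem~\ref{thm_stab} and Lemma~\ref{lem_local}(2), $\Delta$ has a splitting. Since $\Gamma_v\le\Delta$, condition~(2) follows.

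For a special edge with support $\alpha_1\cup\alpha_1'\cup\alpha_2$, the curves $\alpha_1$ and~$\alpha_1'$ become isotopic on~$\Sigma_2$. So $\Delta$ contains the stabilizers of both ends, and the classes at both ends come from one splitting of~$\Delta$. This is condition~(3).
\end{proof}

The group $\Mod(\Sigma_g)$ is finitely presented, and $\I_g$ is finitely generated for $g\ge3$. So Theorem~\ref{thm_main} follows from Theorems~\ref{thm_crit} and~\ref{thm_tame}.

\part{Genus three}

\section{Two complexes of curves}\label{section_links}

\subsection{Sphere with six punctures}
Divide the punctures into two triples $\{a_1,a_2,a_3\}$ and $\{b_1,b_2,b_3\}$. Let $\Lambda_6$ be the full subcomplex of the curve complex spanned by the curves that have a side containing punctures from only one triple.

\begin{propos}\label{propos_sphere}
The complex $\Lambda_6$ is simply connected.
\end{propos}

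We use the following form of the Lefschetz theorem.

\begin{fact}[Goresky--MacPherson {\cite[Part~II, \S1.2]{GoMa88}}]\label{fact_GM}
Let $M$ be a connected nonsingular complex algebraic variety of dimension~$n$, and let $h\colon M\to\mathbb P^k$ be a morphism with finite fibres, not necessarily proper. Let $U_\delta$ be the preimage of the $\delta$-neighbourhood of an arbitrary hyperplane. For sufficiently small $\delta>0$, the map $\pi_i(U_\delta)\to\pi_i(M)$ is an isomorphism for $i<n-1$.
\end{fact}

\begin{proof}[Proof of Proposition~\ref{propos_sphere}]
For each permutation $\pi$ of $1,2,3$, put
$$
h_\pi=\frac{\prod_{j\ne\pi(i)}(a_i-b_j)}{\prod_{i<j}(a_i-a_j)(b_i-b_j)}.
$$
Every point occurs twice in the numerator and twice in the denominator. So $h_\pi$ is an invertible function on the moduli space~$\CM_{0,6}$. Up to sign, the ratios of these functions include the cross-ratios of all quadruples $a_i,a_k,b_j,b_l$, which determine the configuration. Hence the map $h=[1:(h_\pi)_\pi]\colon\CM_{0,6}\to\mathbb P^6$ is injective.

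Consider the boundary divisor of $\overline\CM_{0,6}$ on which a set $J$ of two or three punctures collides. The order of $h_\pi$ along it is the sum of the exponents of the factors that have both points in~$J$. If $J$ lies in one triple, this order is $-1$ or~$-3$, independently of~$\pi$. Let $D$ be the union of these divisors. If $J$ is \textit{mixed}, that is, meets both triples, the order is $0$ when $J$ contains a pair $\{a_i,b_{\pi(i)}\}$, and $1$ otherwise.

A maximal collection of boundary divisors with a common point is given either by three disjoint pairs, or by a partition into two three-element sets with a pair chosen in each. In the first case, the mixed pairs extend to a matching~$\pi$. In the second case, choose a mixed pair in each mixed three-element set, taking the given pair if it is mixed, and extend to a matching. In both cases $h_\pi$ has order~$0$ along all mixed divisors of the collection. Thus the $h_\pi$ have the same polar divisor, and their zero divisors have no common point. So $h$ extends to a morphism $\overline\CM_{0,6}\to\mathbb P^6$, and $D$ is the preimage of the hyperplane on which the first coordinate vanishes.

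Apply Fact~\ref{fact_GM} with $n=3$ to this hyperplane. We obtain that the preimage $\widetilde U_\delta$ of~$U_\delta$ in Teichm\"uller space is simply connected for small~$\delta$. Let $V_\varepsilon$ be the subset of Teichm\"uller space on which some vertex of~$\Lambda_6$ has hyperbolic length less than~$\varepsilon$. For small~$\varepsilon$, the collar lemma and Fenchel--Nielsen coordinates show that the sets $\{\operatorname{length}(c)<\varepsilon\}$ form a good cover of~$V_\varepsilon$ with nerve~$\Lambda_6$. Hence $V_\varepsilon\simeq\Lambda_6$, and the inclusions $V_{\varepsilon'}\subseteq V_\varepsilon$ are homotopy equivalences. Both families, $\widetilde U_\delta$ and~$V_\varepsilon$, come from fundamental systems of neighbourhoods of the compact set~$D$. So $V_{\varepsilon'}\subseteq\widetilde U_\delta\subseteq V_\varepsilon$ for suitable parameters. The proposition follows.
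\end{proof}

\subsection{Torus with four punctures}
Denote the punctures by $m,q_1,n,q_2$. Let $\Lambda_4^0$ be the graph whose vertices are the curves that bound a disc containing exactly $m,q_1$ or exactly $n,q_2$, with edges given by disjointness. A \textit{cut} is a pair of curves that divides the torus into two annuli, one containing $m,q_1$ and the other containing $n,q_2$. The vertices disjoint from a cut span a complete bipartite graph. Attach a cone over this graph for each cut, and call the result~$\Lambda_4$.

\begin{propos}\label{propos_torus}
The graph $\Lambda_4^0$ is connected, and $\Lambda_4$ is simply connected.
\end{propos}

\begin{proof}
Let $S$ be the torus punctured at $m$ and~$n$, and let $B(S)$ be its pure braid group on the points $q_1,q_2$. Place $q_1$ near~$m$ and $q_2$ near~$n$, and let $d$ and~$u$ be small circles around these two pairs. Pushing $q_1$ outside~$u$ gives a subgroup $F_1\le B(S)$, and pushing $q_2$ outside~$d$ gives a subgroup~$F_2$. Both are copies of the rank~$3$ free group $\pi_1(S)$, and $T_d\in F_1$, $T_u\in F_2$.

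The group $B(S)$ is transitive on the edges of~$\Lambda_4^0$. The stabilizers of $u$, of~$d$, and of the edge~$ud$ give an amalgam with a natural map
$$
\bigl(F_1\times\langle T_u\rangle\bigr)*_{\langle T_d,T_u\rangle}\bigl(\langle T_d\rangle\times F_2\bigr)\longrightarrow B(S).
$$
If this map is onto, then $\Lambda_4^0$ is connected and $\pi_1(\Lambda_4^0)$ is its kernel.

For a non-separating simple arc $a$ in~$S$ with both ends at~$n$, put $F_1(a)=\pi_1(S\setminus a)$. This is a free factor of rank~$2$ in~$F_1$. The loops in $F_2$ that run along~$a$ commute with~$F_1(a)$ in $B(S)$. Each of these commutators corresponds to a $4$-cycle in $\Lambda_4^0$ that is disjoint from the cut bounding a neighbourhood of $a\cup n$. So it dies in~$\Lambda_4$. Let $\widehat B$ be the quotient of the amalgam by all these commutators. It suffices to prove that $\widehat B\to B(S)$ is an isomorphism.

The lifts of the puncture $n$ to the universal cover of~$S$ correspond to the cosets $p=g\langle T_u\rangle$ in~$F_2$. Define $j_p\colon F_1\to\widehat B$ by $j_p(y)=gyg^{-1}$. If $p$ and~$p'$ are joined by a lift of an arc~$a$ as above, then $j_p=j_{p'}$ on~$F_1(a)$. Hence the group $K_{pp'}=\langle j_p(F_1),j_{p'}(F_1)\rangle$ is generated by four elements.

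If two arcs $a,a'$ cut the torus into a square, then $F_1(a)$ and $F_1(a')$ generate~$F_1$. Consider a triangulation of the torus with the single vertex~$n$, and a lift $pp'p''$ of the triangle that misses~$m$. It follows that each of $j_p(F_1)$, $j_{p'}(F_1)$, $j_{p''}(F_1)$ lies in the subgroup generated by the other two. So $K_{pp'}=K_{p'p''}=K_{pp''}$.

Now fix $a$ and~$a'$. Each corner of the square can be cut off by a diagonal so that the resulting triangle misses~$m$. Therefore consecutive lifts of $a$ and~$a'$ at a common end give the same group~$K_{pp'}$. The lifts of $a$ and~$a'$ form a connected graph, so all these groups equal one group~$K$. It contains all $F_2$-conjugates of~$F_1$ and is generated by them, so it is normal in~$\widehat B$.

Think of $q_2$ as dividing $a$ into two arcs. The image of $K$ in~$B(S)$ is generated by the pushes of~$q_1$ along the loops that miss at least one of these two arcs. Hence this image is the kernel $\pi_1(S\setminus q_2,q_1)$ of the map that forgets~$q_1$. This kernel is free of rank~$4$, and $K$ has four generators, so $K$ maps onto it isomorphically. Finally, $\widehat B=KF_2$, and $F_2$ maps isomorphically onto the quotient $\pi_1(S,q_2)$ of~$B(S)$. Thus $\widehat B\cong B(S)$.
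\end{proof}

\section{Proof of Theorem~\ref{thm_rank2}}\label{section_rank2}

We use Morse theory in the style of Bestvina and Brady~\cite{BeBr97}, allowing horizontal cells. Let $h$ be a function on a polyhedral complex that is affine on cells. A cell is \textit{horizontal} if $h$ is constant on it. The \textit{top face} of a cell is the face on which $h$ attains its maximum. The cells with a given top face~$\sigma$ determine a subcomplex $L(\sigma)$ of the link of~$\sigma$, called the \textit{descending link}. The union of these cells is a cone, with apex in the interior of~$\sigma$, over the union of their faces that do not contain~$\sigma$. Radial projection identifies the base of this cone with $\partial\sigma*L(\sigma)$.

We order horizontal cells first by the value of~$h$ and then by dimension. If the cells are added in the order of their top faces, then each step attaches a cone over $\partial\sigma*L(\sigma)$.

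Following Hatcher and Margalit~\cite{HaMa12}, as Minahan~\cite{Min23} does, we take for $h$ the \textit{weight} $\wt\bigl(\sum n_i\gamma_i\bigr)=\sum n_i$ on $\CB(x)$. Let $g=3$, let $\sigma$ be a horizontal cell with support~$M$, and let $z$ be an interior point of~$\sigma$. For each component $S$ of $\Sigma_3\setminus M$, the cycles $z\pm t\,\partial S$ lie in~$\sigma$ for small~$t$. Hence $S$ has equally many tops and bottoms.

\begin{lem}\label{lem_rank}
Every cell $\tau$ with top face $\sigma$ has the same rank as~$\sigma$.
\end{lem}

\begin{proof}
The rank is $3$ minus the total genus of the complement of the support. Call the curves of~$\tau$ outside~$M$ \textit{new}. It suffices to show that a new curve~$c$ lying in a component~$S$ of positive genus separates~$S$. The Euler characteristic of $S$ is at least~$-4$, so $S$ has at most two bottoms.

Take an interior point $z'$ of~$\tau$, and write $z'-z=\sum p_j\,\partial S_j$, where the $S_j$ are the components of the complement of the support of~$\tau$. At each new curve, the coefficient~$p_j$ on the lower side exceeds that on the upper side. Let $Y$ be the union of those $S_j\subseteq S$ whose coefficient is at least the one on the lower side of~$c$. Then $c$ occurs in~$\partial Y$, and all new curves in $\partial Y$ have coefficient~$+1$. So $z+t\,\partial Y\in\tau\setminus\sigma$ for small $t>0$, and therefore $\wt(\partial Y)<0$. As $Y$ contains at most two bottoms of~$S$, the curve $c$ is the only new curve in~$\partial Y$. Thus $c$ separates~$S$.
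\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rank2}]
By Lemma~\ref{lem_rank}, the contractible complex $\CB(x)$ is obtained from~$\CB'$ by successively attaching cones over $\partial\sigma*L(\sigma)$, where $\sigma$ runs over the horizontal cells of rank~$3$. So it suffices to show that these complexes are simply connected.

For such a cell, all components~$S$ are planar, so every new curve~$c$ separates its component. Let $Y_c$ be its lower side. A cycle supported on $M$ and a family of new curves has the form $z+\sum s_S\,\partial S+\sum t_c\,\partial Y_c$ with $t_c\ge0$. Hence a cell containing~$\sigma$ has top face~$\sigma$ exactly when $\wt(\partial Y_c)<0$ for all its new curves. This inequality says that the bottoms of~$S$ in~$Y_c$ outnumber the tops of~$S$ in~$Y_c$ by at least two. Conversely, any disjoint family of such curves defines a cell. Indeed, if a nonempty subset of the curves had zero sum in homology, then adding it to~$z$ would increase the weight, contrary to the formula above.

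There are two possibilities. If $\Sigma_3\setminus M$ is a six-holed sphere, then $\sigma$ is a vertex and $L(\sigma)=\Lambda_6$, which is simply connected by Proposition~\ref{propos_sphere}. Otherwise $\Sigma_3\setminus M$ consists of two four-holed spheres. Then $\sigma$ is an edge and $L(\sigma)$ is the join of two nonempty sets. So $\partial\sigma*L(\sigma)$ is the suspension of a connected graph.
\end{proof}

\section{Genus two with two marked points}\label{section_two}

Fix points $q_1,q_2\in\Sigma_2$ and a simple arc $\lambda$ from $q_2$ to~$q_1$. The Birman exact sequence is
$$
1\longrightarrow B\longrightarrow\PMod(\Sigma_2\setminus\{q_1,q_2\})\longrightarrow\Mod(\Sigma_2)\longrightarrow1,
$$
where $B$ is the pure braid group of $\Sigma_2$ on two points. Let $P_\Phi$ denote the preimage of a subgroup $\Phi\le\I_2$. The formula $\mu(g)=[g\lambda-\lambda]$ defines a homomorphism $\mu\colon P_{\I_2}\to H_1(\Sigma_2;\Z)$, which is equivariant under conjugation by the pure mapping class group. It sends the push of either point along a loop to plus or minus the class of the loop. Fix a primitive class $y\in H_1(\Sigma_2;\Z)$, and put $\chi(g)=y\cdot\mu(g)$. This section is devoted to the following result.

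\begin{propos}\label{propos_chi}
There is a finitely generated subgroup $\Phi\le\I_2$ such that the kernel of $\chi\colon P_\Phi\to\Z$ is finitely presented.
\end{propos}

\subsection{The complex $X$}
The complex of cycles $\CT=\CB(y)$ of the closed surface~$\Sigma_2$ is a tree. The support of an edge is a pants decomposition by three non-separating curves. So edges have trivial stabilizers in~$\I_2$, and the weight has slope~$\pm1$ along each edge. Accordingly, an edge at a vertex goes either \textit{up} or \textit{down}.

A one-component vertex has weight~$1$, and all its edges go up to vertices of weight~$2$. The complement of a two-component vertex~$v$ is a four-holed sphere. The down edges at~$v$ correspond to the curves~$c$ on this sphere that separate the tops from the bottoms. The group $(\I_2)_v$ is transitive on these edges, because the pure mapping class group of the sphere is generated by~$T_c$ and a twist about a curve that separates~$\Sigma_2$. The up edges correspond to the other curves on the sphere that do not separate~$\Sigma_2$, with either orientation. An up edge from a vertex of weight~$2$ ends at a vertex of weight~$3$.

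Let $\Theta\subseteq\CT$ be a subtree whose vertices have weight at most~$3$. Consider the positive linear combinations of disjoint pairwise non-isotopic oriented curves on $\Sigma_2\setminus\{q_1,q_2\}$ that are essential in~$\Sigma_2$. Let $X=X(\Theta)$ be the set of those combinations that become points of~$\Theta$ when the marked points are forgotten. Curves that become isotopic must have the same orientation, and their coefficients are added. The supports divide $X$ into convex cells.

The complex $X$ is contractible. To see this, forget the marked points one at a time. The fibre of each forgetful map over a cycle is the tree dual to the preimage of its support in the universal cover; see \cite[\S7]{KLS09}. On face posets, the preimage of the set of cofaces of a cell~$\tau$ retracts to the preimage of~$\tau$ by deleting the curves that do not lie over~$\tau$. So both maps are homotopy equivalences by Quillen's fibre lemma.

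Let $f(z)$ be the intersection number of $z\in X$ with~$\lambda$, where upward crossings count positively. The function $f$ takes integer values at vertices, and $f(gz)-f(z)$ equals $\chi(g)$ up to a fixed sign. If $z,z'$ lie in one cell, then $f(z)-f(z')$ can be computed along a path from $q_2$ to~$q_1$ that crosses each curve at most once. Hence $f$ varies by at most~$6$ on a cell. Our Morse function is
$$
h=f+\tfrac1{10}\wt.
$$

A vertex $z$ of $X$ lies over a vertex $v\in\Theta$ and has the same number of curves. So its complement~$S$ is connected, and $B$ is transitive on the vertices over~$v$. An edge at~$z$ has the form $z+t\,\partial Y$ for a subsurface $Y\subset S$, and the slope of $f$ along it is $\mathbf 1_{q_2\in Y}-\mathbf 1_{q_1\in Y}$. Thus the edge is descending in exactly two cases:
\begin{itemize}
\item[(a)] $q_1\in Y$ and $q_2\notin Y$;
\item[(b)] $Y$ contains both marked points or neither, and the edge lies over a down edge.
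\end{itemize}
The only horizontal cells of positive dimension are the edges that lie over vertices of~$\Theta$ and have both marked points in one annulus between two parallel curves.

\subsection{Descending links of vertices}

\begin{lem}\label{lem_vertex}
For each vertex $v\in\CT$ of weight at most~$3$, there is a finite set $\CE(v)$ of edges at~$v$ such that, whenever $\Theta\supseteq\CE(v)$, every vertex of $X$ over~$v$ has simply connected descending link. If $v$ has two components, then $\CE(v)$ can be chosen to consist of down edges.
\end{lem}

\begin{proof}
Fix a vertex $z$ over~$v$. Let $L^0\subseteq L(z)$ be the part that lies over~$v$. This is the disjointness graph of the curves in~$S$ that enclose either $q_1$ and one bottom, or $q_2$ and one top. We claim that $L(z)$ is obtained from~$L^0$ by successively adding vertices with connected links.

Suppose that $v$ has one component. Then $L^0=\Lambda_4^0$, with $m$ the bottom and $n$ the top. The other vertices of~$L(z)$ are the cuts that lie over edges of~$\Theta$. A descending cell cannot contain two parallel lifts of a curve of such a cut, since the two resulting edges at~$z$ could not both satisfy~(a). So $L(z)$ is the part of~$\Lambda_4$ given by these cuts, and the claim holds.

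Suppose that $v$ has two components, with bottoms $m_1,m_2$ and tops $n_1,n_2$. Then $L(z)$ is the full subcomplex of the curve complex of $S\setminus\{q_1,q_2\}$ spanned by the descending curves. The graph $L^0$ and the descending curves over all down edges of~$\CT$ together span~$\Lambda_6$ for the triples $\{q_1,m_1,m_2\}$ and $\{q_2,n_1,n_2\}$. We add the vertices of $L(z)\setminus L^0$ in three rounds.

First add the curves of type~(a). No two of them are disjoint, and the link of each is the join of two nonempty sets.

Next add the curves $\gamma$ that enclose exactly $m_1,m_2$. On the five-punctured sphere outside~$\gamma$, the link of $\gamma$ is the disjointness graph of the arcs from $q_1$ to~$\gamma$ and the arcs from $q_2$ to $n_1$ or~$n_2$. Choose arcs $e,u_1,u_2$ of these three kinds with disjoint interiors. The path $u_1eu_2$ is a fundamental domain for the pure mapping class group, so it suffices to show that the three stabilizers generate this group. The stabilizer of~$e$ surjects onto the group obtained by forgetting~$q_1$. The kernel is generated by pushes of~$q_1$ around $\gamma$, $n_1$, and~$n_2$, each of which can be chosen to miss $u_1$ or~$u_2$. So the link is connected.

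Finally add the curves that enclose exactly $n_1,n_2$. The link of such a curve contains a connected graph of the same kind. Its remaining vertices come from the second round, and each of them is adjacent in the link to a curve from the first round. This proves the claim.

By the claim, $\pi_1(L^0)\to\pi_1(L(z))$ is onto. The same argument applies to the whole of $\Lambda_4$ or~$\Lambda_6$, so $L^0$ is connected by Propositions \ref{propos_sphere} and~\ref{propos_torus}. The braid group $B(S)$ acts on~$L^0$ with finite quotient and finitely generated vertex stabilizers. Hence its extension by $\pi_1(L^0)$, which acts on the universal cover of~$L^0$, is finitely generated. Since $B(S)$ is finitely presented, $\pi_1(L^0)$ is normally generated by finitely many $B(S)$-orbits of loops. Contract one loop from each orbit in $\Lambda_4$ or~$\Lambda_6$, and let $\CE(v)$ be the set of edges of~$\CT$ used by these contractions. If $\Theta\supseteq\CE(v)$, then $\pi_1(L^0)$ dies in the $B(S)$-invariant complex~$L(z)$.
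\end{proof}

\subsection{Horizontal edges}
Let $\ell$ be a horizontal edge over~$v$. Its marked points lie in an annulus with bottom~$\gamma^-$ and top~$\gamma^+$. Let $\Omega$ be the set of curves in this annulus that separate $\gamma^-,q_1$ from $\gamma^+,q_2$. Then $L(\ell)$ is the join of~$\Omega$ with the set of down edges of $\Theta$ at~$v$. If the latter set is nonempty, then $\partial\ell*L(\ell)$ is simply connected. If $v$ has weight~$1$, then $\partial\ell*L(\ell)$ is the graph $\{\gamma^-,\gamma^+\}*\Omega\subset X$, and we need a further argument.

We say that a cell \textit{precedes}~$\ell$ if its top face either has smaller value of~$h$, or has the same value and is a vertex.

\begin{lem}\label{lem_edge}
Let $o\in\CT$ have weight~$1$, and let $v_1$ be adjacent to~$o$. There is a finite set $\CE'$ of edges at~$v_1$, which contains $v_1o$ and exactly one up edge, with the following property. If $\Theta\supseteq\CE'$ and $\ell$ is a horizontal edge over~$o$, then every loop in $\partial\ell*L(\ell)$ contracts in the union of the cells that precede~$\ell$ and on which $f\ge f(\ell)-6$.
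\end{lem}

\begin{proof}
The essential curves in the twice-punctured annulus are the vertices of the Farey tessellation, and each Farey triangle has exactly one vertex in~$\Omega$. So the fundamental group of $\{\gamma^-,\gamma^+\}*\Omega$ is generated by the $4$-cycles $\gamma^-\beta\gamma^+\beta'$, where $\beta,\beta'\in\Omega$ are opposite vertices of adjacent triangles. The group $B$ is transitive on the horizontal edges over~$o$. The stabilizer of~$\ell$ in $B$ acts on the tessellation as the level~$2$ congruence subgroup, and hence transitively on the unordered pairs $\{\beta,\beta'\}$. As $B$ acts trivially on~$\CT$, it suffices to contract one such $4$-cycle.

Draw the two curves of $v_1$ outside the annulus. This gives a vertex $z\in X$ with $f(z)=f(\ell)$. Identify its complement with the Riemann sphere punctured at $1,\ldots,6$, so that:
\begin{itemize}
\item $1,2$ are the bottoms, $q_2=3$, $q_1=4$, and $5,6$ are the tops;
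\item $\gamma^-$ and $\gamma^+$ surround the segments $[1,2]$ and $[5,6]$, respectively;
\item $1$ and $5$ are sides of different curves of~$z$.
\end{itemize}
The last condition can be arranged by a half-twist about $[5,6]$. Let $U(a,b)$ and $D(a,b)$ be the semicircles with diameter $[a,b]$ in the upper and lower half-planes. Consider the arcs
\begin{align*}
d_1&=U(2,4),&d_2&=U(4,\tfrac{11}2)\cup D(1,\tfrac{11}2),&d_3&=D(1,4),\\
u_1&=D(3,5),&u_2&=D(\tfrac32,3)\cup U(\tfrac32,6),&u_3&=U(3,6).
\end{align*}
Each $d_i$ joins $q_1$ to a bottom, each $u_j$ joins $q_2$ to a top, and $d_i\cap u_j=\varnothing$ for $|i-j|\le1$. We use the same letter for an arc and the curve that surrounds it. Let $\beta$ and~$\beta'$ surround $[1,2]\cup d_1$ and $[1,2]\cup d_3$. They are the two vertices opposite to the Farey edge formed by the curves around $[1,3]$ and $[3,4]$. All the curves $\gamma^\pm,\beta,\beta',d_i,u_j$ are descending directions at~$z$.

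Consider the following four $4$-cycles in the link of~$z$:
$$
\gamma^-u_1d_2u_3,\qquad d_1\gamma^+d_3u_2,\qquad d_1u_1d_2u_2,\qquad d_2u_2d_3u_3.
$$
In each of them, the union of the first and third arcs is disjoint from the union of the second and fourth. So the $4$-cycle is coned off by a curve that separates these two unions. In the first three cases this curve separates $\{1,2,4\}$ from $\{3,5,6\}$ and lies over a down edge. In the last case, $d_2\cup d_3$ is a circle around~$5$ and $u_2\cup u_3$ is a circle around~$2$. So the curve separates $\{1,4,5\}$ from $\{2,3,6\}$, and by our choice of labels it lies over an up edge. All four curves are descending of type~(a). Let $\CE'$ consist of $v_1o$ and the edges under these four curves.

The curve $\beta$ is disjoint from $\gamma^\pm,d_1,u_1$, and $\beta'$ is disjoint from $\gamma^\pm,d_3,u_3$. We obtain homotopies of paths in~$L(z)$:
$$
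\beta\gamma^-\beta'\simeq\beta u_1\gamma^-u_3\beta'\simeq\beta u_1d_2u_3\beta'\simeq\beta d_1u_2d_3\beta'\simeq\beta d_1\gamma^+d_3\beta'\simeq\beta\gamma^+\beta'.
$$
The second homotopy uses the first $4$-cycle, the fourth uses the second, and the middle one uses the last two. No simplex used here contains both a curve enclosing exactly $1,2$ and a curve enclosing exactly $5,6$.

Project this contraction radially from~$z$ to the faces that do not contain~$z$. The $4$-cycle $\gamma^-\beta\gamma^+\beta'$ of~$L(z)$ goes to the $4$-cycle of~$X$ with the same name. The faces used satisfy $f\ge f(\ell)-6$. Their vertices have $h<h(z)=h(\ell)+\frac1{10}$, hence $h\le h(\ell)$. None of these faces contains a horizontal edge of height~$h(\ell)$, since the support of such an edge is a pair of curves of the kind just excluded. So all of them precede~$\ell$.
\end{proof}

\subsection{Proof of Proposition~\ref{propos_chi}}
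Fix $o$ and~$v_1$ as in Lemma~\ref{lem_edge}. Let $\Theta_0$ be the finite tree formed by $\CE(o)$, the edge $ov_1$, and the up edge in~$\CE'$. Each vertex $v\ne o$ of~$\Theta_0$ has a down edge in~$\Theta_0$. Choose finitely many elements of $(\I_2)_v$ that carry this edge to all the edges of~$\CE(v)$ and, if $v=v_1$, also to all the down edges of~$\CE'$. Let $\Phi$ be generated by the chosen elements, and put $\Theta=\Phi\Theta_0$. Each generator fixes a vertex of~$\Theta_0$, so $\Theta$ is a subtree. It contains $\CE'$ and the sets $\CE(v)$ for all $v\in\Theta_0$. By symmetry under~$\Phi$, the conclusions of Lemmas \ref{lem_vertex} and~\ref{lem_edge} hold over all vertices of~$\Theta$, and every two-component vertex of $\Theta$ has a down edge in~$\Theta$.

Let $X_0\subseteq X_+\subseteq X$ be the unions of the cells on which $|f|\le6$ and on which $f\ge-6$, respectively. We obtain $X_+$ from $X_0$ by adding, in the order given by~$h$, the cells whose top face $\sigma$ has $f\ge7$. Each attaching complex $\partial\sigma*L(\sigma)$ is connected. It is either simply connected or, by Lemma~\ref{lem_edge}, its loops contract in the part already built. So $X_0\subseteq X_+$ induces isomorphisms on $\pi_0$ and~$\pi_1$. The half-twist about~$\lambda$ acts on~$X$, preserves the weight, and changes the sign of~$f$. Hence the same argument with the function $-f+\frac1{10}\wt$ applies to $X_+\subseteq X$. Thus $X_0$ is simply connected.

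The group $P_\Phi$ acts on $X$ with finitely many orbits of cells, and so does $\ker\chi$ on~$X_0$. All cell stabilizers lie in $\ker\chi$. The stabilizer of a cell in~$B$ is a product of pure braid groups of the complementary regions. Its stabilizer in $P_\Phi$ is an extension, by this group, of a finite-index subgroup of the stabilizer in~$\Phi$ of a cell of~$\Theta$. The group $\Phi$ is free of finite rank and acts on $\Theta$ with trivial edge stabilizers, so its vertex stabilizers are free of finite rank. Thus all cell stabilizers are finitely presented. A group that acts on a simply connected complex with finite quotient and finitely presented stabilizers is finitely presented~\cite{Bro84}. \qed

\section{End of the proof of Theorem~\ref{thm_stab}}\label{section_end}

We pass from one character to all characters using the symmetries of the Bieri--Neumann--Strebel--Renz invariants $\Sigma^1$ and~$\Sigma^2$. This device was applied to the Johnson filtration by Ershov and He~\cite{ErHe18} and by Church, Ershov, and Putman~\cite{CEP22}. We need only the following properties of these invariants.

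\begin{fact}\label{fact_Sigma}
Let $P$ be a finitely presented group, and let $n\in\{1,2\}$.

\textnormal{(1)} The set $\Sigma^n(P)$ is an open cone in $\Hom(P,\R)\setminus\{0\}$. A subgroup containing $[P,P]$ is of type~$F_n$ if and only if all nonzero characters that vanish on it lie in~$\Sigma^n(P)$ \textnormal{\cite{BNS87,Ren89}}.

\textnormal{(2)} If a character is nonzero on each element of a finite generating set whose commutation graph is connected, then it lies in $\Sigma^1(P)$ \textnormal{(see~\cite{KMM15})}.

\textnormal{(3)} Let $P$ be the fundamental group of a finite graph of finitely presented groups. If the restrictions of a character to the vertex groups lie in~$\Sigma^2$ and its restrictions to the edge groups lie in~$\Sigma^1$, then it lies in~$\Sigma^2(P)$ \textnormal{\cite{Mei97}}.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm_stab}]
Identify $\Sigma_3\setminus\alpha$ with $\Sigma_2\setminus\{q_1,q_2\}$. The stabilizer of the oriented curve~$\alpha$ maps onto the pure mapping class group of this surface, with kernel~$\langle T_\alpha\rangle$. An element of the stabilizer acts trivially on $H_1(\Sigma_2,\{q_1,q_2\})=H/\Z[\alpha]$ if and only if it acts on~$H$ by a power of~$t_{[\alpha]}$. Therefore $(\I_3)_\alpha\cong\ker\mu$, and the kernel in assertion~(1) is $B\cap\ker\mu$.

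Let $0\ne\eta\in H^1(\Sigma_2;\R)$. Choose a symplectic basis on all of whose vectors $\eta$ is nonzero. Realize it by standard systems of loops $a_1,b_1,a_2,b_2$ at~$q_1$ and $a_1',b_1',a_2',b_2'$ at~$q_2$. We take both points on a separating curve, with the loops of index~$1$ on one side and those of index~$2$ on the other, and with $a_1$ disjoint from~$a_1'$. The eight pushes along these loops generate~$B$. Pushes along disjoint loops commute, so their commutation graph is connected. By Fact~\ref{fact_Sigma}(2),
\begin{equation}\label{eq_Sigma1}
\eta\circ\mu\in\Sigma^1(B)\qquad\text{for all }\eta\ne0.
\end{equation}
Assertion (1) now follows from Fact~\ref{fact_Sigma}(1).

Identify $H^1(\Sigma_2;\R)$ with $H_1(\Sigma_2;\R)$. By Proposition~\ref{propos_chi} and Fact~\ref{fact_Sigma}(1), there is an open cone $O$ containing $\pm y$ such that $\eta\circ\mu\in\Sigma^2(P_\Phi)$ for all $\eta\in O$. The $\Sp_4(\Z)$-orbit of any $\eta\ne0$ meets~$O$: we may first arrange that $\eta\cdot y\ne0$, and then $t_y^k\eta\in O$ for large~$k$. By compactness of the sphere, finitely many translates of~$O$ cover all $\eta\ne0$. So there are conjugates $\Phi_1,\ldots,\Phi_m\le\I_2$ of~$\Phi$ under $\Mod(\Sigma_2)$ such that each $\eta\circ\mu$ lies in some $\Sigma^2(P_{\Phi_i})$.

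Let $L\le\ker\mu$ be finitely generated, and let $\Phi_0$ be its image in the free group~$\I_2$. The abstract free product $\Psi=\Phi_0*\Phi_1*\cdots*\Phi_m$ is free of finite rank. Let $P$ be the pullback of $P_{\I_2}\to\I_2$ along $\Psi\to\I_2$. For each $i\ge1$, the group $P$ is a multiple HNN extension of $P_{\Phi_i}$ with finitely many edge groups, all equal to~$B$. By \eqref{eq_Sigma1} and Fact~\ref{fact_Sigma}(3), we have $\eta\circ\mu\in\Sigma^2(P)$ for all $\eta\ne0$. Hence the kernel of $\mu$ on~$P$ is finitely presented. Since $L\le P_{\Phi_0}\le P$, the inclusion of $L$ into $(\I_3)_\alpha$ factors through this kernel.
\end{proof}

\part{Higher finiteness properties}

\section{Proof of Theorem~\ref{thm_Fn}}\label{section_Fn}

A finitely presented group of type $FP_n$ is of type~$F_n$. By Theorem~\ref{thm_main}, it therefore suffices to show that if $N=\I_g$ is of type~$FP_n$ and $1\le n\le g-3$, then it is of type~$FP_{n+1}$. The groups $G=\Mod(\Sigma_g)$ and $Q=\Sp_{2g}(\Z)$ are of type~$F_\infty$ \cite{Iva87,BoSe73}. See~\cite{Bro82} for the homological algebra used below.

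Let $C=(C_n\to\cdots\to C_0)$ be a partial resolution of~$\Z$ by finitely generated free $\Z N$-modules, and put $R=\ker(C_n\to C_{n-1})$. We must prove that $R$ is finitely generated. We change the definitions of Subsection~\ref{subsection_tame} as follows.
\begin{itemize}
\item The symbol $\ncl{W}$ denotes the submodule generated by~$W$. A subset of $R$ is bounded if it lies in a finitely generated submodule of~$R$.
\item A lift of $q$ consists of a preimage $a\in G$ of~$q$ and an augmentation-preserving chain map $\varphi\colon C\to C$ that is semilinear over~$a$, that is, $\varphi(bc)=aba^{-1}\varphi(c)$ for $b\in N$.
\item Let $\varphi$ and $\psi$ be semilinear over $a$ and~$ba$, where $b\in N$. We write $\varphi\equiv_A\psi$ if $b\varphi$ and~$\psi$ are semilinearly chain homotopic as maps to the complex $C/A=(C_n/A\to C_{n-1}\to\cdots\to C_0)$.
\end{itemize}
Properties (P1) and (P2) still hold, because homotopic maps to $C/A$ agree on~$R$. Property~(P3) follows from the comparison theorem for resolutions, since $C_n$ is finitely generated. Sections \ref{section_tame} and~\ref{section_crit} used nothing about lifts except (P1)--(P3) and Lemma~\ref{lem_L}. So the boundedness of~$R$, and with it Theorem~\ref{thm_Fn}, follows from the next two lemmas.

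\begin{lem}
Lemma~\ref{lem_L} holds in the present setting, if $\theta_s$ is chosen to be the multiplication by~$s$ for $s\in S\cap N$.
\end{lem}

\begin{proof}
By (P3), for all sufficiently large finite sets~$W$, the finitely many relators of~$G$ act trivially on $M_W=R/\overline W$. Then $M_W$ is a $G$-module, compatibly with its $N$-module structure, and $\varinjlim_WM_W=0$. The projections $R\to M_W$ define compatible $Q$-invariant classes
$$
c_W\in H^{n+1}(N;M_W)=\operatorname{coker}\bigl(\Hom_N(C_n,M_W)\to\Hom_N(R,M_W)\bigr).
$$
Take the direct limit of the Lyndon--Hochschild--Serre spectral sequences with coefficients in~$M_W$. Its rows $0,\ldots,n$ vanish, since $N$ is of type~$FP_n$ and $Q$ is of type~$FP_\infty$. Its abutment vanishes, since $G$ is of type~$FP_\infty$. Therefore $\varinjlim H^{n+1}(N;M_W)^Q=0$, and $c_W=0$ for some~$W$. For this~$W$, the projection $R\to M_W$ extends to~$C_n$, so $M_W$ is finitely generated. Add representatives of its generators to~$W$.
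\end{proof}

\begin{lem}
For primitive~$x$, the subgroup $\langle t_x\rangle$ is tame in the present setting.
\end{lem}

\begin{proof}
Let $\Gamma=N\rtimes\langle T\rangle$ be the preimage of $\langle t_x\rangle$. Consider the complex $\widehat C=\varinjlim_A(C/A)^\Z$, where $A$ runs over the finitely generated submodules of~$R$. Let $T$ act on it by $(Tc)_k=c_{k+1}$, and let $b\in N$ act on the entry with index~$k$ by $T^kbT^{-k}$. The only nonzero homology modules of $\widehat C$ are $H_0=\Z^\Z$ and $H_n=\CV=\varinjlim_A(R/A)^\Z$.

The recursion in the proof of Lemma~\ref{lem_Lang} shows that $z-1$ is bijective on~$\CV$ for every $z$ of degree one. Let $\gamma$ be a vertex of a simplex $\sigma$ of~$\CC_x$. The setwise stabilizer of $\sigma$ in~$\Gamma$ is generated by $T_\gamma$ and elements of~$\I_g$, so it fixes $\sigma$ pointwise \cite[Corollary~1.8]{Iva92}. Since $T_\gamma$ is central in~$\Gamma_\sigma$ and has degree one, we get $H^*(\Gamma_\sigma;\CV)=0$. Hence the equivariant cohomology $H^*_\Gamma(\CC_x;\CV)$ vanishes. By Fact~\ref{fact_Cx}, $H^j(\Gamma;\CV)$ injects into it for $j\le g-2$. Thus $H^{n+1}(\Gamma;\CV)=0$.

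Let $D$ be a free resolution of $\Z$ over~$\Z\Gamma$. The only obstruction to a $\Gamma$-equivariant chain map $\xi\colon D\to\widehat C$ inducing the diagonal $\Z\to\Z^\Z$ lies in $H^{n+1}(\Gamma;\CV)$. So such a map exists. Choose an augmentation-preserving $N$-equivariant chain map $\iota\colon C\to D$. Since $C_n$ is free, $\xi\iota$ lifts to a chain map $(\varphi_k)\colon C\to C^\Z$, and $\varphi_k$ is semilinear over~$T^k$. We have $\iota(R)\subseteq\partial D_{n+1}$ and $\widehat C_{n+1}=0$, so $\xi\iota(R)=0$. This says that the family $(\varphi_k)$ is admissible.

Finally, let $\theta$ be a lift that is semilinear over~$T$. The maps $\iota\theta$ and $T\iota$ are semilinearly chain homotopic, and hence so are $\xi\iota\theta$ and~$T\xi\iota$. As $C$ has a finite basis, this homotopy identity already holds in one complex $(C/A)^\Z$. Thus $\varphi_k\theta\equiv_A\varphi_{k+1}$ for all~$k$.
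\end{proof}

\end{document}
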